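\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vol}{\operatorname{vol}}

\title{Boundary slopes, the Thurston norm and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Let $M$ be a hyperbolic 3-manifold of finite volume $V$. We prove that the unit ball of the Thurston norm of $M$ has at most $C^V$ faces and that, if $M$ has one cusp, it has at most $C^V$ boundary slopes. The constant $C$ is universal, and nothing is assumed about the genus of the surfaces or the injectivity radius of $M$. Exponential growth occurs in both cases. By contrast, every finite set of two or more slopes is the set of boundary slopes of a graph manifold.
\end{abstract}

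\section{Definitions and background}

Two basic finiteness theorems govern the incompressible surfaces in a 3-manifold. Hatcher \cite{Ha} proved that a manifold bounded by a torus has finitely many boundary slopes, and W. Thurston \cite{Th} proved that the unit ball of his norm has finitely many faces. Both sets can be studied through a triangulation. For cusped manifolds this is usually done with spunnormal surfaces, using Walsh's normalization theorem \cite{Wa}; see for example \cite{CTW}. The counts obtained in this way depend on the number of tetrahedra, which is unbounded among hyperbolic manifolds of bounded volume. The purpose of this paper is to show that the volume alone controls both counts, and to determine their order of growth.

All 3-manifolds are compact, connected and oriented. We call $M$ \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume $\vol(M)$. Then $\partial M$ is a possibly empty union of tori.

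\begin{definition}
A properly embedded two-sided surface is \emph{essential} if each of its components has $\chi\le 0$ and is incompressible and boundary-incompressible.
\end{definition}

We use two standard facts about an irreducible manifold $X$ bounded by incompressible tori. First, a connected, two-sided, incompressible surface that is boundary-compressible is a boundary-parallel annulus. Second, by the loop theorem, a connected essential surface $P$ is $\pi_1$-injective, and no arc of $P$ joining distinct components of $\partial P$ is homotopic rel endpoints into $\partial X$.

\begin{definition}
Let $S$ be an essential surface in $M$. Orient the curves of $\partial S$ so that any two on the same torus are homologous in that torus. The resulting element of $H_1(\partial M;\mathbb{R})$ is a \emph{boundary class} of $S$. If $\partial M$ is a single torus and $\partial S\neq\emptyset$, the isotopy class of an unoriented component of $\partial S$ is a \emph{boundary slope} of $M$.
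\end{definition}

These orientations need not come from an orientation of $S$. A subspace of $H_1(\partial M;\mathbb{R})$ is \emph{isotropic} if the intersection form vanishes on it.

\begin{definition}
For a compact surface $S$, let $\chi_-(S)$ be the sum of $\max(0,-\chi)$ over the components of $S$. The \emph{Thurston norm} $\|z\|$ of an integral class $z\in H_2(M,\partial M)$ is the least value of $\chi_-$ on properly embedded oriented surfaces representing $z$.
\end{definition}

When $M$ is hyperbolic this extends to a norm on $H_2(M,\partial M;\mathbb{R})$ whose unit ball is a rational polytope \cite{Th}. By a \emph{face} we mean a non-empty proper face of this polytope, of any dimension. Our main result is the following. Its proof is completed in Section \ref{finite}.

\begin{theorem}\label{main}
There is a constant $C$ such that the following hold for every hyperbolic 3-manifold $M$.
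\begin{enumerate}
\item There is a collection of at most $C^{\vol(M)}$ isotropic subspaces of $H_1(\partial M;\mathbb{R})$ such that every essential surface in $M$ has a boundary class in one of them. In particular, if $M$ has one cusp then it has at most $C^{\vol(M)}$ boundary slopes.
\item The unit ball of the Thurston norm of $M$ has at most $C^{\vol(M)}$ faces.
\end{enumerate}
\end{theorem}

Thus the Thurston norm balls of the hyperbolic manifolds of volume at most $V$ fall into finitely many combinatorial types, and each has at most $C^V$ fibered faces. By \cite{CCGLS}, the Newton polygon of the $A$-polynomial of a one-cusped $M$ has at most $2C^{\vol(M)}$ sides. If every closed essential surface in such an $M$ is boundary-parallel, then at most $C^{\vol(M)}$ Dehn fillings of $M$ are Haken or reducible, since these fillings are along boundary slopes \cite{Ha}.

The next two results, proved in Appendix \ref{examples}, show that the bounds have the right form and that the hypothesis cannot be dropped.

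\begin{theorem}\label{sharp}
There are hyperbolic knot exteriors $M$ of arbitrarily large volume with at least $1.04^{\vol(M)}$ boundary slopes. There are hyperbolic 3-manifolds $M$ of arbitrarily large volume whose Thurston norm balls have at least $1.2^{\vol(M)}$ faces.
\end{theorem}

\begin{theorem}\label{realize}
Let $B$ be a finite set of at least two slopes on a torus $T$. There is an irreducible graph manifold with incompressible boundary $T$ whose set of boundary slopes is exactly $B$.
\end{theorem}

Graph manifolds have zero simplicial volume, so simplicial volume does not bound the number of boundary slopes in general.

Earlier geometric bounds involve the genus. Hass, Rubinstein and Wang \cite{HRW} and Agol \cite{Ag1} bound the number of slopes of surfaces of a given genus. Lackenby and Tsvietkova \cite{LT} bound the number of essential surfaces in terms of the volume and the Euler characteristic. Earlier bounds that are independent of the genus involve a triangulation of $M$. For slopes these come from work of Jaco and Sedgwick \cite{JS}, and for the norm from work of Tollefson and Wang \cite{TW} and Cooper and Tillmann \cite{CT}.

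Our proof is assembled largely from known tools. Following J{\o}rgensen and Thurston, we drill out the short geodesics and triangulate what is left. Lemma \ref{form} is a normal surface version of Hatcher's argument; compare \cite{JS}. The oriented coordinates and the gluing in Lemma \ref{build} are those of \cite{CT}. What we add is a way of counting that does not depend on how the short geodesics are filled back in, although surfaces may cross them arbitrarily often. For the norm this requires control of the spheres that filling can create, which comes from Lemma \ref{nospheres}. We do not find the best value of $C$, and we do not answer the questions on fibers and immersed surfaces that close \cite{Wa}.

\section{Geodesic links}\label{links}

A \emph{geodesic link} $L$ in a hyperbolic manifold $M$ is a finite, possibly empty, union of disjoint simple closed geodesics. Its exterior $X$ is again hyperbolic \cite{Ko, Ag2}, so it is irreducible and has incompressible boundary. We call the components of $\partial X\setminus\partial M$ the \emph{drilled tori}. Triangulations are not required to be simplicial.

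\begin{lemma}\label{thick}
There is a constant $K$ such that every hyperbolic $M$ contains a geodesic link whose exterior has a triangulation with at most $K\vol(M)$ tetrahedra and exactly one vertex on each boundary component.
\end{lemma}

\begin{proof}
Without the condition on vertices this is the theorem of J{\o}rgensen and Thurston, proved in detail by Kobayashi and Rieck \cite{KR}. If $\partial X\neq\emptyset$, replace the triangulation by one with the fewest tetrahedra. By Jaco and Rubinstein \cite[Sections 5 and 6]{JR}, a minimal triangulation of an irreducible, boundary-irreducible manifold with boundary, other than a ball, has exactly one vertex on each boundary component.
\end{proof}

\begin{definition}
A properly embedded surface $P\subset X$ is \emph{meridional} if each of its boundary curves on a drilled torus is a meridian of $L$. Capping these curves with meridian disks gives a surface $\widehat P\subset M$.
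\end{definition}

The following is where we need the components of $L$ to be geodesics.

\begin{lemma}\label{nospheres}
If $P\subset X$ is connected, essential and meridional, then $\chi(\widehat P)\le 0$.
\end{lemma}

\begin{proof}
The surface $\widehat P$ is orientable, so we must exclude a disk and a sphere. The boundary of a disk would be trivial in $\partial M$, since $\partial M$ is incompressible. But $P$ is $\pi_1$-injective and is not a disk, so it has no trivial boundary curve.

Suppose that $\widehat P$ is a sphere, and lift it to a sphere $\Sigma\subset\mathbb{H}^3$. The preimage $\Lambda$ of $L$ is a locally finite union of disjoint geodesic lines. It meets $\Sigma$, because $P$ is not a sphere. Choose a round ball $B$ that contains $\Sigma$ in its interior, with center off $\Lambda$ and boundary transverse to $\Lambda$. On each arc of $B\cap\Lambda$, the distance from the center has exactly one critical point, a minimum. Hence $(B,B\cap\Lambda)$ is a trivial tangle.

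Let $\lambda$ be an arc of this tangle that meets $\Sigma$. There is a disk $E\subset B$ with $E\cap\Lambda=\lambda$, bounded by $\lambda$ and an arc of $\partial B$. Make $E$ transverse to $\Sigma$. Since $\Sigma$ misses $\partial B$, some component $\alpha$ of $E\cap\Sigma$ is an arc with both endpoints on $\lambda$. It joins two distinct points of $\Sigma\cap\Lambda$, and it cobounds a subdisk of $E$ with a subarc of $\lambda$. Remove a thin neighborhood of $\Lambda$ and project to $X$. We obtain an arc of $P$ that joins distinct boundary components and is homotopic rel endpoints into a drilled torus. This is impossible, as $P$ is essential.
\end{proof}

\section{Normalization}\label{normalization}

From now on $M$ is hyperbolic, and $L$, $X$ and a triangulation of $X$ with $t\le K\vol(M)$ tetrahedra are given by Lemma \ref{thick}. A \emph{normal surface} meets each tetrahedron in normal disks. There are four types of triangle and three types of quadrilateral, and an embedded surface uses at most one quadrilateral type in each tetrahedron. The \emph{weight} of a surface is its number of intersections with the edges.

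\begin{description}
\item{Step 0:} Coordinates on the boundary.

Let $T$ be a component of $\partial X$, with the boundary orientation. It has two triangles and three edges. Number the edges modulo 3 in the order in which they occur around one triangle; the other triangle gives the same cyclic order. For a normal curve system on $T$, let $x_i$ be the number of its arcs in a triangle that miss edge $i$. Both triangles give the same vector $x=(x_1,x_2,x_3)$.

We recall the classification of these systems; see \cite{JS}. The system has no trivial component exactly when some $x_i$ is zero, and in that case $x$ is determined by its isotopy class. Suppose that $x_{i+2}=0$. Let $e_i$ and $e_{i+1}$ be the normal curves parallel to edges $i$ and $i+1$, oriented so that both cross edge $i+2$ in one fixed direction. Then the system has an orientation in which all components are parallel and each edge is crossed in one direction only, with homology class
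\[
[x]=x_ie_i+x_{i+1}e_{i+1}.
\]
The sign $\varepsilon=e_i\cdot e_{i+1}=\pm1$ depends on neither $i$ nor $T$, since any two such configurations differ by an orientation-preserving homeomorphism. So if $x_{i+2}=y_{i+2}=0$, then
\begin{equation}\label{pairing}
[x]\cdot[y]=\varepsilon\,(x_iy_{i+1}-x_{i+1}y_i).
\end{equation}

\item{Step 1:} Drill.

Let $S$ be an essential surface in $M$. Isotope it to meet $L$ transversely in as few points as possible, and set $F=S\cap X$. Then $F$ is meridional and $\widehat F=S$. We claim that $F$ is essential.

Its components have $\chi\le0$. The boundary of a compressing disk $D$ for $F$ would bound a disk $D'\subset S$ that meets $L$. The sphere $D\cup D'$ bounds a ball, and pushing $D'$ across it would reduce $|S\cap L|$. So $F$ is incompressible. A boundary-parallel annulus in $F$ would give either a sphere or a boundary-parallel annulus in $S$, according to whether or not its boundary lies on a drilled torus. Neither occurs, and the claim follows.

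\item{Step 2:} Minimize the weight.

Isotope $F$ in $X$ to a normal surface of least weight in its isotopy class. This is possible because $F$ is essential. The surface $\widehat F$ is still isotopic to $S$. We call $F$ a \emph{drilled normal form} of $S$.
\end{description}

Since we use a compact triangulation and do not spin, no exception is needed for fibers. We will apply the following theorem of Jaco and Tollefson \cite[Section 6]{JT}, in the form given by Tollefson \cite[Theorem 4.2]{To}. It extends a theorem of Jaco and Oertel \cite{JO} on closed surfaces.

\begin{theorem}\label{carrier}
Let $F$ be an essential normal surface of least weight in its isotopy class, in a triangulated irreducible and boundary-irreducible 3-manifold. If $G$ is a two-sided normal surface all of whose disk types occur in $F$, then $G$ is essential.
\end{theorem}

\section{Finiteness}\label{finite}

We begin with boundary classes. Let $f$ be an oriented triangle, with edges numbered cyclically. For two systems of normal arcs in $f$, with coordinates $x$ and $y$ as in Step 0, put
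\[
\omega_f(x,y)=\sum_{i \bmod 3}(x_iy_{i+1}-x_{i+1}y_i).
\]
Thus a pair of arcs cutting off corners $a$ and $b$ contributes $0$ if $a=b$, contributes $1$ if the edge from $a$ to $b$ follows the orientation of $\partial f$, and contributes $-1$ otherwise. Reversing the orientation of $f$ changes the sign of $\omega_f$. For normal surfaces $F$ and $G$ we write $\omega_f(F,G)$ for the value on their arcs in $f$.

\begin{lemma}\label{form}
Suppose that the normal surfaces $F$ and $G$ together use at most one quadrilateral type in each tetrahedron. Then
\[
\sum_{f\subset\partial X}\omega_f(F,G)=0.
\]
\end{lemma}

\begin{proof}
An interior face receives opposite orientations from its two sides. It is therefore enough to show that the sum over the four faces of a tetrahedron $abcd$ vanishes. By bilinearity we may check this on pairs of disks, and by antisymmetry on pairs of different types.

The triangles at $a$ and $b$ share the faces $abc$ and $abd$. These faces orient the edge $ab$ oppositely, so the two contributions cancel.

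Now take the triangle at $a$ and the quadrilateral that separates $ab$ from $cd$. In the face $acd$ both cut off $a$, and the triangle misses the face $bcd$. The quadrilateral cuts off $c$ in $abc$ and $d$ in $abd$. If the first of these faces is oriented as $(a,b,c)$, then the second is oriented as $(b,a,d)$, and the contributions are $-1$ and $1$. With the other orientation both signs change. Up to symmetry there are no further cases.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}(1).}
Let $S$ be essential, with drilled normal form $F$. Assign to $S$ a \emph{label} consisting of
\begin{itemize}
\item a quadrilateral type in each tetrahedron, such that $F$ uses no other, and
\item an index on each torus of $\partial M$ at which the coordinate of $\partial F$ is zero.
\end{itemize}
There are at most $2t$ tori in $\partial M$, so there are at most $3^{3t}$ labels. By Step 0, the label picks out a boundary class $\beta(S)$, the sum of the classes $[x]$ over the tori of $\partial M$.

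Let $S$ and $S'$ have the same label, and apply Lemma \ref{form} to their drilled normal forms. On a drilled torus both boundaries are multiples of the normal meridian. That torus contributes zero, whatever the meridian is. By (\ref{pairing}), the tori of $\partial M$ contribute $2\varepsilon\,\beta(S)\cdot\beta(S')$. Hence $\beta(S)\cdot\beta(S')=0$, and the classes with a given label span an isotropic subspace.

If $\partial M$ is one torus, an isotropic subspace has dimension at most one, so it accounts for at most one slope. Any $C\ge 27^K$ will do. \qed

\vskip .2in

We turn to the norm. An \emph{oriented type} of normal disk or arc is a type together with a transverse orientation. There are $14t$ oriented disk types. A vector $u\in\mathbb{R}^{14t}$ determines, linearly, the number of arcs of each oriented type in each face of each tetrahedron.

On a drilled torus $T$, let $\mu_T^+$ and $\mu_T^-$ be the vectors of oriented arc numbers of the normal meridian, with its two transverse orientations. The meridian crosses each edge in one direction only, so these two vectors have disjoint supports.

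\begin{definition}
Let $\sigma$ be a set of oriented disk types that involves at most one unoriented quadrilateral type in each tetrahedron. The \emph{cone} $\mathcal{C}_\sigma$ is the set of non-negative vectors $u$ supported in $\sigma$ such that:
\begin{enumerate}
\item on each interior face, the oriented arc numbers from the two sides agree;
\item on each drilled torus $T$, the vector of oriented arc numbers has the form $a_T\mu_T^++b_T\mu_T^-$.
\end{enumerate}
\end{definition}

The coefficients $a_T$ and $b_T$ are linear functions of $u$, and they are automatically non-negative. They are integers when $u$ is integral, because the coordinate vector of a connected essential curve is primitive. The cone $\mathcal{C}_\sigma$ is the intersection of a rational subspace with an orthant. A vector in it whose support is all of $\sigma$ lies in its relative interior. The cones depend on the meridians, but there are never more than $2^{14t}$ of them.

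Define a linear function $\widehat\chi$ on $\mathcal{C}_\sigma$ as follows. Each disk counts $1$. Each side of a disk counts $-1/2$ if it lies in an interior face and $-1$ if it lies in $\partial X$. Each corner of a disk counts $1/d$, where $d$ is the number of tetrahedron edges identified to form the edge containing it. Finally, add $\sum_T(a_T+b_T)$. This function ignores transverse orientations. On the vector of an embedded meridional normal surface $G$ its value is $\chi(\widehat G)$.

\begin{lemma}\label{build}
There is a linear map $h:\mathcal{C}_\sigma\to H_2(M,\partial M;\mathbb{R})$ with the following property. For each integral $u\in\mathcal{C}_\sigma$, the class $h(u)$ is represented by a proper map of a compact oriented surface $R$ with $\chi(R)=\widehat\chi(u)$. The Euler characteristic of each component of $R$ is $\widehat\chi(u')$ for some integral $u'\in\mathcal{C}_\sigma$. If $u$ is the vector of an embedded oriented meridional surface $F$, then $h(u)=[\widehat F]$.
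\end{lemma}

\begin{proof}
Place the disks prescribed by $u$ disjointly in each tetrahedron. Across an interior face, match the arcs of each oriented type in order of their distance from the vertex that they cut off. Gluing by this matching gives an abstract oriented surface $R_0$. After adjusting the disks so that matched arcs coincide, we have a proper map $R_0\to X$. It need not be an embedding.

We check that it has no branch points. Fix a directed edge $e$. In each tetrahedron around $e$, list the disks that cross $e$ positively, in the order in which $e$ meets them before the adjustment. In a face containing $e$, the arcs that cross $e$ positively have two oriented types. One cuts off the tail of $e$, the other cuts off the head, and all arcs of the first type precede all arcs of the second. The gluing respects the order within each type, so it takes the $j$th member of one list to the $j$th member of the next. The same holds for the opposite direction on $e$. Hence each vertex of $R_0$ on $e$ uses exactly one corner from each tetrahedron edge identified to $e$. The weights in the definition of $\widehat\chi$ therefore count the cells of $R_0$ correctly, and likewise those of each component.

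On a drilled torus $T$, the arcs that cross a given directed edge positively all belong to one of $\mu_T^+$ and $\mu_T^-$, and we have just seen that they are joined in order. So the boundary of $R_0$ on $T$ consists of $a_T$ copies of $\mu^+_T$ and $b_T$ copies of $\mu^-_T$. Cap them with meridian disks to form $R$. The vector $u'$ of any component of $R_0$ lies in $\mathcal{C}_\sigma$, and the corresponding component of $R$ has Euler characteristic $\widehat\chi(u')$.

Edge loops of $X$ generate $H_1(M)$. By duality, $[R]$ is determined by its intersection numbers with these loops. These are signed counts of disks, so they are linear in $u$. This defines $h$ on integral vectors, and hence on $\mathcal{C}_\sigma$. The same counts determine $[\widehat F]$ when $u$ is the vector of $F$.
\end{proof}

Let $z\ne0$ be an integral class. Choose a norm-minimizing surface for $z$ and discard its components with $\chi\ge0$, which are null-homologous because $M$ is hyperbolic. The remaining surface $S$ is essential, since a compression or boundary-compression would lower $\chi_-$. Let $F$ be a drilled normal form of $S$. Write $v(z)$ for its vector of oriented disk numbers, and $\sigma(z)$ for the support of $v(z)$. Then
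\begin{equation}\label{taut}
h(v(z))=z \qquad\text{and}\qquad -\widehat\chi(v(z))=\|z\|.
\end{equation}

\begin{lemma}\label{linear}
For every $u\in\mathcal{C}_{\sigma(z)}$ we have $\|h(u)\|=-\widehat\chi(u)$.
\end{lemma}

\begin{proof}
First let $u$ be integral and non-zero. Forget the transverse orientations. Then $2u$ is the vector of an embedded two-sided meridional normal surface $G$, all of whose disk types occur in $F$. By Theorem \ref{carrier}, $G$ is essential. Applying Lemma \ref{nospheres} to its components gives
\[
2\widehat\chi(u)=\chi(\widehat G)\le0.
\]

This holds for every integral vector of the cone. So each component of the surface $R$ of Lemma \ref{build} has $\chi\le 0$, and $\chi_-(R)=-\widehat\chi(u)$. Gabai \cite[Corollary 6.18]{Ga} proved that $\chi_-(R)\ge\|[R]\|$ for every proper map of a compact oriented surface $R$. Therefore the function
\[
g(u)=-\widehat\chi(u)-\|h(u)\|
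\]
is non-negative on integral vectors. By homogeneity and continuity it is non-negative on the whole cone.

The function $g$ is concave, and by (\ref{taut}) it vanishes at the relative interior point $v(z)$. Given $u$ in the cone, write $v(z)=su+(1-s)w$ with $w$ in the cone and $0<s<1$. Then $0\ge sg(u)+(1-s)g(w)$, which forces $g(u)=0$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}(2).}
For each face, choose an integral class $z$ in the cone over its relative interior. We show that $\sigma(z)$ determines the face.

Suppose that $\sigma(z)=\sigma(z')=\sigma$. Both $v(z)$ and $v(z')$ lie in the relative interior of $\mathcal{C}_\sigma$. If they are equal then $z=z'$. Otherwise they are interior points of a segment $I\subset\mathcal{C}_\sigma$. Let $\ell$ be a linear functional with $\ell\le\|\cdot\|$. By Lemma \ref{linear}, the non-negative function
\[
u\mapsto\|h(u)\|-\ell(h(u))
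\]
is affine on $I$. If it vanishes at one interior point of $I$, it vanishes on all of $I$. Hence $\ell(z)=\|z\|$ if and only if $\ell(z')=\|z'\|$. So $z/\|z\|$ and $z'/\|z'\|$ lie in the same supporting hyperplanes of the unit ball, and therefore in the relative interior of the same face.

It follows that there are at most $2^{14t}$ faces. Both parts of the theorem hold with $C=2^{14K}$. \qed

\section{Further directions}
We end with three problems suggested by these results.
\begin{description}
\item (1) What is the true exponential growth rate of the largest number of boundary slopes, or of faces, as a function of volume? Our upper bound passes through the constant $K$, and is presumably far too large.

\item (2) Which finite sets are the boundary slope sets of hyperbolic manifolds? Such a set has at least two elements \cite{CS}, but the proof of Theorem \ref{realize} produces only graph manifolds. Can hyperbolic manifolds of arbitrarily large volume have a bounded number of boundary slopes?

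\item (3) Can the exterior in Lemma \ref{thick} be given an ideal triangulation with essential edges and $O(\vol(M))$ tetrahedra? By \cite{Wa}, every drilled surface that is not a virtual fiber would then be spunnormal in a triangulation of size linear in the volume.
\end{description}

\appendix
\section{Proofs of Theorems \ref{sharp} and \ref{realize}}\label{examples}

\noindent\emph{Proof of Theorem \ref{sharp}.}
The first examples are read off from the classification of Hatcher and Thurston \cite{HT}. Write
\[
[b_1,\dots,b_m]=1/(b_1-1/(b_2-\cdots-1/b_m)).
\]
Each expansion $p/q\equiv[b_1,\dots,b_m] \pmod{\mathbb{Z}}$ with all $|b_i|\ge2$ gives a boundary slope $2(n-n_0)$ of the two-bridge knot $K_{p/q}$. Here $n$ is the number of positive entries minus the number of negative entries, and $n_0$ is the same quantity for the expansion with all entries even.

Let $k$ be even and let $p/q=[4,-4^2,4^3,\dots,-4^k]$. This is a knot, and $n_0=0$. For $a\ge2$, the value of a continued fraction is unchanged by the substitution
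\[
\dots,b,\,a,\,c,\dots\ \longmapsto\ \dots,b-1,\underbrace{-2,\dots,-2}_{a-1},c-1,\dots
\]
and by the same substitution with all signs reversed. At either end of the expansion the missing neighbor is omitted, and the value is unchanged modulo $\mathbb{Z}$.

Let $J\subset\{1,\dots,k\}$ contain no two consecutive integers, and substitute at every position in $J$. Since the signs alternate, the neighboring entries grow in absolute value. We obtain the boundary slope $2\sum_{i\in J}(-4)^i$. Distinct sets $J$ give distinct slopes. The number of these sets is a Fibonacci number, and is at least $\tau^k$, where $\tau=(1+\sqrt5)/2$.

These two-bridge knots are not torus knots, so they are hyperbolic. Each has a diagram with $k$ twist regions, so its volume is less than $10.15\,k$ by the appendix to \cite{La}. Since $\tau^{1/10.15}>1.04$, the stated bound holds. The volumes tend to infinity by Theorem \ref{main}.

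For the norm, take the $n$-fold cyclic cover of the Whitehead link exterior defined by linking number with one component. The two components have linking number zero, so the cover has $n+1$ cusps, and its first Betti number is at least $n+1$. Its volume is $n$ times $3.66\ldots$\,. A polytope of dimension at least $n+1$ has more than $2^n$ faces, and $2^{1/3.67}>1.2$. \qed

\vskip .2in

\noindent\emph{Proof of Theorem \ref{realize}.}
Write $B(N)$ for the set of boundary slopes of $N$. We use induction on $|B|$, and the fact that a connected essential surface in an irreducible Seifert fibered space is isotopic to a vertical or a horizontal one \cite{Notes}.

Let $B=\{f,s\}$. Choose a basis $d,f$ of $H_1(T)$, so that $s$ is the direction of $d+ef$ for some $e\in\mathbb{Q}$. Write $e$ as a sum of two rational numbers, neither an integer. Take these, with the appropriate sign convention, as the Seifert invariants of a manifold over the disk with two exceptional fibers and fiber slope $f$. It contains an essential vertical annulus. It also contains horizontal surfaces, and their slope is the rationally null-homologous slope $s$. So its set of boundary slopes is $B$.

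Now let $|B|\ge3$ and choose $f\in B$. Let $W$ be Seifert fibered over an annulus, with one exceptional fiber of order two, with $\partial W=T\sqcup T'$, and with fiber slope $f$ on $T$. Both inclusions of boundary tori induce isomorphisms on $H_1(\,\cdot\,;\mathbb{Q})$. They define a bijection $\psi$ from slopes on $T'$ to slopes on $T$. Every horizontal surface in $W$ has slopes $s$ on $T$ and $\psi^{-1}(s)$ on $T'$ for some $s\ne f$, and every $s\neq f$ occurs.

By induction there is a graph manifold $N$ with incompressible boundary $T'$ and $B(N)=\psi^{-1}(B\setminus\{f\})$. Let $N'=W\cup_{T'}N$. This is irreducible and has incompressible boundary. We claim that $B(N')=B$.

There is a vertical annulus in $W$ with boundary on $T$ that separates the exceptional fiber from $T'$. It cuts $N'$ into a copy of $N$ and a solid torus in which it winds twice. It is therefore essential, and $f\in B(N')$.

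For $s\in B\setminus\{f\}$, take a horizontal surface in $W$ and an essential surface in $N$, both with slope $\psi^{-1}(s)$ on $T'$. Glue enough parallel copies of each to match along $T'$, and pass to the frontier of a regular neighborhood to make the result two-sided. Its pieces on both sides of the incompressible torus $T'$ are essential, so it is incompressible. A component that meets $T$ has negative Euler characteristic, and so is essential. Thus $s\in B(N')$.

Conversely, let $S\subset N'$ be essential with slope $s\ne f$. Isotope it to meet $T'$ in as few curves as possible. Then $S\cap W$ and $S\cap N$ are essential. A component of $S\cap W$ that meets $T$ cannot be vertical, so it is horizontal and meets $T'$ with slope $\psi^{-1}(s)$. Hence $\psi^{-1}(s)\in B(N)$, and $s\in B$. \qed

\end{document}
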